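# Symplectic monodromy detects good reduction of Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A degeneration of Calabi–Yau threefolds can have trivial monodromy on cohomology and still admit no smooth filling. We prove that a polarized family of Calabi–Yau threefolds has good reduction if and only if its *symplectic* monodromy is trivial. As an algebraic consequence, smooth polarized families of Calabi–Yau threefolds extend across subsets of codimension two in a smooth base. In every dimension, symplectic monodromy of finite order gives a filling with terminal singularities after base change. Examples show that "terminal" cannot be improved to "smooth" in any dimension greater than three.

## 1. Introduction

A *Calabi–Yau manifold* is a smooth connected complex projective variety $M$ of dimension $n\ge3$ with trivial canonical bundle and $H^1(\mathcal O_M)=H^2(\mathcal O_M)=0$. Singular cohomology has rational coefficients throughout.

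Let $C$ be a smooth algebraic curve and $0\in C$. We shrink $C$ around $0$ freely. Let $X^*\to C\setminus\{0\}$ be a smooth projective family of Calabi–Yau manifolds with a relatively ample line bundle $L$. The family has *good reduction* if it extends to a smooth projective family over $C$ on which $L$ extends to a relatively ample bundle.

Choose a closed 2-form representing $c_1(L)$ that is Kähler on the fibres. Parallel transport around a small circle about $0$ defines the *symplectic monodromy*
$$\varphi\in\pi_0\operatorname{Symp}(M,\omega_M)$$
of a nearby fibre $M$. By Moser's argument it is independent of choices up to conjugacy. Since $b_1(M)=0$, the condition $\varphi=1$ says that parallel transport is a Hamiltonian diffeomorphism.

### Previous results

For K3 surfaces, finite monodromy on cohomology gives a smooth filling after base change, by Kulikov [Ku] and Persson–Pinkham [PP]. Kollár–Laza–Saccà–Voisin [KLSV] extended this, up to birational modification, to hyperkähler manifolds.

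For Calabi–Yau manifolds, finite monodromy gives a filling with canonical singularities after base change [Wa, Fu, KLSV]. It need not give a smooth one. Counterexamples include:

- the $A_2$ degenerations of Clemens, Friedman and Morgan (see [Wa, CvS]);
- Voisin's nodal degenerations [Vo];
- the double octics of Cynk and van Straten [CvS], with an arithmetic version by Chmiel–Oczko [CO].

Further obstructions to smooth fillings come from motivic zeta functions (Lunardon–Nicaise [LN]) and from the BCOV invariant (Eriksson–Freixas i Montplet [EF]). On the symplectic side, Seidel [Se2] proved infinite order results for Dehn twists and weighted homogeneous singularities. The Floer cohomology of the local monodromy of an isolated hypersurface singularity was studied in [McL, FP]. To my knowledge, no monodromy criterion characterizing good reduction of Calabi–Yau threefolds was known.

### New results

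**Theorem A.** *A polarized family of Calabi–Yau threefolds has good reduction if and only if $\varphi=1$. Hence a base change of ramification index $k$ has good reduction if and only if $\varphi^k=1$.*

No assumption is made on the singularities of any model. For example, in the Cynk–van Straten family $\varphi^2$ acts trivially on cohomology, but Theorem A shows that it has infinite order for every polarization.

**Theorem B.** *Let $n\ge3$ and suppose that $\varphi$ has finite order. After a finite base change, $X^*$ extends to a flat projective family with trivial canonical class whose central fibre is normal, irreducible and has terminal singularities.*

**Corollary C (purity).** *Let $B$ be a smooth complex variety and $B^\circ\subset B$ an open set whose complement has codimension at least two. Every smooth polarized family of Calabi–Yau threefolds over $B^\circ$ extends to a smooth polarized family over $B$.*

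**Theorem D.** *For every $n\ge4$ there is a polarized family of Calabi–Yau $n$-folds with $\varphi=1$ that has good reduction after no finite base change. The analogue of Corollary C also fails for every $n\geq4$.*

### Method and foundations

We compute the low-energy Floer complex of the monodromy from a semistable model. Counting holomorphic sections shows that certain low-energy classes survive to all energies. A non-terminal central fibre then produces too many classes in degree two. In dimension three, a terminal singularity violates a Morse inequality in degree three. Finally, a Gromov–Witten identity shows that $L$ stays ample.

The Floer computation is inspired by McLean's spectral sequence [McL], Seidel's use of nonnegative curvature [Se3], and the log PSS map of Ganatra–Pomerleano [GP]. Bai–Haney [BH] use a related map in degree zero for maximally unipotent degenerations. The Gromov–Witten argument builds on [LMP, McD].

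We use classical Floer theory for $c_1=0$ [HS]. We also use the rational Floer differential and genus zero Gromov–Witten invariants of general closed symplectic manifolds [FO, Pa]. The section counts are derived from that Floer differential, so no new virtual construction is needed.

## 2. Reduction to two propositions

**Proposition 2.1.** *Let $f:X\to\Delta$ be a polarized projective family over a disc, with $X$ smooth, Calabi–Yau fibres over $\Delta\setminus\{0\}$, and reduced simple normal crossing fibre $X_0=D_0+\dots+D_r$. Suppose*
$$K_X\sim\sum a_iD_i,\qquad a_0=0,\qquad a_i\ge1\ \ (i\ge1).$$
*Put $U=D_0\setminus\bigcup_{i\ge1}D_i$. Up to homotopy, parallel transport identifies $U$ with a subdomain of $M$. Assume that $\varphi=1$, that $b_1(U)=0$, and that $H^2(M)\to H^2(U)$ is injective. Then $a_i\ge2$ for all $i\ge1$, and*
$$b_3(M)-b_2(M)\le b_3(U)-b_2(U).\tag{1}$$

**Proposition 2.2.** *Let $Y\to C$ be a smooth projective family of Calabi–Yau threefolds. Let $L$ be a line bundle that is nef on $Y_0$ and ample on the other fibres. If its symplectic monodromy is trivial, then $L$ is ample on $Y_0$.*

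These are proved in §§3–5 and §6 respectively. We also need to perturb the polarization.

**Lemma 2.3.** *Suppose $\varphi=1$ for $L$, and let $A$ be relatively ample. Then $\varphi=1$ for $L+\delta A$, for all small rational $\delta>0$.*

*Proof.* Trivialize the family over a circle as $M\times S^1$ so that the fibre forms in class $L$ all equal $\omega_M$. The fibre forms in class $A$ become a loop of cohomologous closed forms on $M$. By convexity this loop extends to a family $\alpha_z$ of such forms over a disc. For small $\delta$ the forms $\omega_M+\delta\alpha_z$ are symplectic and cohomologous, and Moser's argument applies. ∎

### Proof of Theorems A and B

Good reduction implies $\varphi=1$, because the circle bounds a disc of smooth polarized fibres. Conversely, suppose that $\varphi$ has finite order.

**Step 1: a model with canonical central fibre.** This step follows [KLSV]. After a finite base change we may assume that $\varphi=1$ and that there is a semistable model. Since $H^2(\mathcal O_M)=0$, we may also assume that divisors on $X^*$ span $H^2(M)$.

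By [Fu, Theorems 1.1 and 1.2], a minimal model program gives a $\mathbb Q$-factorial terminal model $Y$ with $K_Y\sim0$. It changes only the central fibre. Either all components of $Y_0$ are uniruled, or $Y_0$ is irreducible with canonical singularities.

The monodromy on $H^n$ is trivial. By the Clemens–Schmid sequence, the geometric genera of the components of the semistable fibre therefore sum to $1$. So one component is not uniruled, and it is not contracted by the program. Hence $Y_0$ is irreducible and canonical. By inversion of adjunction, $(Y,Y_0)$ is plt.

Extend $L$ to a $\mathbb Q$-divisor on $Y$. Run the minimal model program of [BCHM] for a small multiple of an effective divisor in its class. All contracted curves lie in the irreducible fibre $Y_0$, so every step is a flop. We obtain a model with the same properties on which $L$ is relatively nef.

**Step 2: terminal singularities.** Resolve the singularities and apply semistable reduction [KKMS]. After a further base change, which leaves $Y_0$ unchanged, we obtain a projective morphism $\pi:X\to Y$ from a semistable model. It can be chosen to be an isomorphism off $\operatorname{Sing}Y_0$, with
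$$\pi^{-1}(\operatorname{Sing}Y_0)=D_1\cup\dots\cup D_r.$$
Let $D_0$ be the strict transform of $Y_0$, so that $U=Y_0^{\rm reg}$. Then $K_X\sim\sum a_iD_i$, where the $a_i$ are the log discrepancies of the plt pair $(Y,Y_0)$. Thus $a_0=0$ and $a_i\ge1$ otherwise. Adjunction gives
$$K_{D_0}=\pi^*K_{Y_0}+\sum_{i\ge1}(a_i-1)D_i|_{D_0}.\tag{2}$$

We check the remaining hypotheses of Proposition 2.1.

- For $A$ relatively ample on $X$, the class $\pi^*L+\delta A$ is relatively ample. It has trivial monodromy by Lemma 2.3.
- The sheaves $R^jf_*\mathcal O_Y=R^jf_*\omega_Y$ are torsion free [Ko], so they vanish for $j=1,2$. Hence $H^1(\mathcal O_{Y_0})=0$. As $Y_0$ has rational singularities, $b_1(D_0)=0$. The exceptional divisors of $D_0\to Y_0$ are linearly independent in $H^2(D_0)$ by the negativity lemma. The Gysin sequence now gives $b_1(U)=0$.
- Every class in $H^2(M)$ comes from a $\mathbb Q$-Cartier divisor $\alpha$ on $Y$. If it vanishes on $U$, then $\pi^*\alpha|_{D_0}$ is cohomologous to a combination of exceptional divisors. For $A'$ relatively ample on $Y$, it follows that $\alpha\cdot A'^{\,n-1}=\alpha^2\cdot A'^{\,n-2}=0$ on $Y_0$, and hence on $M$. The Hodge index theorem gives $\alpha|_M=0$.

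Proposition 2.1 and (2) show that $Y_0$ is terminal. This proves Theorem B.

**Step 3: smoothness.** Let $n=3$. Gorenstein terminal threefold singularities are isolated hypersurface singularities [KM, §5.3]. The fibre $M$ is obtained from $Y_0$ by replacing neighbourhoods of these points with Milnor fibres, which are bouquets of 3-spheres. If $\mu$ is the total Milnor number, we get an exact sequence
$$0\to H^2(M)\to H^2(U)\to\mathbb Q^\mu\to H^3(M)\to H^3(U)\to0.$$
By (1), $\mu=0$. So $Y_0$ is smooth, and Proposition 2.2 shows that $L$ is ample on it. Thus the family has good reduction after a finite base change.

**Step 4: descent.** Suppose $\varphi=1$ for the original family. We may take the base change to be Galois. By uniqueness of smooth polarized models [MM], the Galois group acts on the smooth model.

Let $g$ generate the stabilizer of a point over $0$. Parallel transport for an invariant form identifies $\varphi$ with the class of $g^{\pm1}|_{Y_0}$. So $g|_{Y_0}$ is a Hamiltonian diffeomorphism of finite order. On a closed symplectic manifold with $c_1=0$, such a diffeomorphism is the identity [AS].

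The stabilizer therefore acts by pseudoreflections along $Y_0$, and the quotient is smooth over $C$. The extension of $L$ to the quotient is relatively ample because its pullback is. ∎

## 3. A model for the monodromy

In §§3–5 we work under the hypotheses of Proposition 2.1. Shrinking $\Delta$, choose a Kähler form $\omega$ on $X$ in the integral class of the polarization.

For a closed 2-form that is symplectic on the fibres, the *horizontal planes* are the orthogonal complements of the fibres. The *curvature* is the restriction of the form to these planes. Hamiltonian vector fields satisfy $\iota_{V_G}\omega=dG$. Thus $\omega_M+d(G\,d\theta)$, on a product with base coordinates $(\rho,\theta)$, has curvature $\partial_\rho G\,d\rho\wedge d\theta$.

Write $t=|t|e^{2\pi i\vartheta}$. A *closed orbit* is a closed horizontal lift of a circle $|t|=\varepsilon$, traversed once. Let $\Sigma=\operatorname{Sing}X_0$.

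### 3.1. There are no closed orbits near $\Sigma$

**Lemma 3.1.** *There is $\eta_0>0$ with the following property. Let $\omega$ be a Kähler form on the unit ball of $\mathbb C^{n+1}$ that is $\eta_0$-close in $C^1$ to the standard form. Let $f=z_0\cdots z_p$ with $p\ge1$. Then no closed orbit meets the ball of radius $\eta_0$.*

*Proof.* Otherwise there are forms $\omega_\nu\to\omega_{\rm std}$ and closed orbits $\gamma_\nu$ through points $p_\nu\to0$. We may assume $r_\nu:=\min_{i\le p}|z_i(p_\nu)|=|z_0(p_\nu)|$. Pass to a subsequence so that $z_i(p_\nu)/r_\nu\to\zeta_i\ne0$ for $i$ in a set $I\ni0$, while the ratio tends to infinity for the other $i\le p$.

Translate $p_\nu$ to the origin and rescale by $1/r_\nu$. The horizontal lifts of $\partial_\vartheta$ converge to the lift for the standard metric and the function $\prod_{i\in I}(\zeta_i+w_i)$. Its flow rotates $\zeta_i+w_i$ with frequency
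$$\frac{|\zeta_i|^{-2}}{\sum_{j\in I}|\zeta_j|^{-2}}.$$
The limit orbit is closed, so these frequencies are integers. Hence $I=\{0\}$, and the rescaled orbits converge in $C^1$ to a unit circle in the $w_0$-line.

Let $\xi$ generate the real flow $(z_0,z_1)\mapsto(e^sz_0,e^{-s}z_1)$. It is tangent to the fibres, so $\iota_\xi\omega_\nu$ vanishes on $\gamma_\nu$. By Stokes' theorem, $\mathcal L_\xi\omega_\nu$ integrates to zero over the cone on $\gamma_\nu$ with vertex $p_\nu$. But
$$\mathcal L_\xi\omega_\nu\to2\,dx_0\wedge dy_0-2\,dx_1\wedge dy_1$$
uniformly. So the integral is $r_\nu^2(2\pi+o(1))$, a contradiction. ∎

**Lemma 3.2.** *The form $\omega$ can be chosen in its class so that some neighbourhood $\mathcal N$ of $\Sigma$ meets no closed orbit.*

*Proof.* Let $s_i$ be the section defining $D_i$, and fix Hermitian metrics. Replace $\omega$ by
$$\omega+\eta\sum_i\sqrt{-1}\,\partial\bar\partial\log(|s_i|^2+\lambda),$$
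with $\eta>0$ small and fixed, and $\lambda>0$ small.

Cover $\Sigma$ by finitely many small charts. In each, complete the forms $\nabla s_i$, for the components meeting the closed chart, to a coframe. The matrix of the new form is $B+\operatorname{diag}(\mu_i)$. Here $B$ is positive and bounded above and below independently of $\lambda$. The entry $\mu_i$ equals $\eta\lambda(|s_i|^2+\lambda)^{-2}$ in the direction $\nabla s_i$, and is zero in the added directions.

Multiply this matrix on both sides by $\operatorname{diag}((1+\mu_i)^{-1/2})$. The result is still bounded above and below. Along $D_i$ its $i$-th row tends uniformly to the $i$-th unit row as $\lambda\to0$. So for small $\lambda$, the conormals of distinct components are as close to orthogonal as we wish at every point of $\Sigma$.

Fix such a $\lambda$. At each point of $\Sigma$ there are coordinates in which $f$ is a constant multiple of $z_0\cdots z_p$ and the form is nearly standard at the origin. After a dilation, Lemma 3.1 applies. ∎

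### 3.2. Flattening over the smooth locus

Write $X_0\setminus\Sigma=\bigsqcup D_i^\circ$. On this set, write the curvature of $\omega$ as $h\,d|t|^2\wedge d\vartheta$. The function $h$ is a positive constant times $|df|^{-2}$, so it is proper.

It has no critical points near $\Sigma$. Indeed, on the branch $z_0=0$ we have $|df|^2=|z_1\cdots z_p|^2|dz_0|^2$. The derivative of $\log h$ along the radial field in $z_1$ therefore tends to $-2$.

Choose $c_1<c_2<c_3$, with $c_1$ above all critical values and $\{h\ge c_1\}\subset\mathcal N$. Put
$$W=\{h\le c_1\}=\bigsqcup W_i,\qquad W'=\{h\le c_2\}.$$
Each $W_i$ is a deformation retract of $D_i^\circ$. Choose a smooth function $g$ that vanishes on $(-\infty,c_1]$, has positive derivative on $(c_1,\infty)$, and is the identity on $[c_2,\infty)$.

**Lemma 3.3.** *For small $\varepsilon$ there is a closed 2-form $\Omega_X$ on $f^{-1}(\bar\Delta_\varepsilon)$ with the following properties.*

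1. *It is cohomologous to $\omega$, equals $\omega$ on the fibres and near $\Sigma$, and has nonnegative curvature.*
2. *On an embedded product $W'\times\bar\Delta_\varepsilon$ it equals $\omega_M+d(g(h)|t|^2d\vartheta)$.*
3. *Its monodromy around $|t|=\varepsilon$ has no fixed point outside $W'$.*

*Proof.* Radial parallel transport embeds $\{h\le c_3+2\}\times\bar\Delta_\varepsilon$ in $X$. The radial homotopy formula gives
$$\omega=\omega_M+d(\tilde h\,|t|^2d\vartheta),$$
with $\tilde h$ smooth and $\tilde h|_{t=0}=h$. Replace $\tilde h$ by
$$\hat h=g(h)+\chi(h)(\tilde h-h),$$
where $\chi=0$ for $h\le c_2$ and $\chi=1$ for $h\ge c_3$. For small $\varepsilon$ the function $|t|^2\hat h$ is nondecreasing in $|t|$. This gives (1) and (2).

In the product region, parallel transport around $|t|=\varepsilon$ is the Hamiltonian flow of $\varepsilon^2\hat h$. It preserves $W'$. An orbit meeting $\{c_2<h\le c_3+1\}$ at a point $x$ has velocity $\varepsilon^2(V_h(x)+O(\varepsilon))$ throughout. Since $|V_h(x)|$ is bounded below, it is not closed. An orbit avoiding $\{h\le c_3+1\}$ is an orbit for $\omega$ and lies in $\mathcal N$, so it is not closed either. ∎

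Fix such an $\varepsilon$, small enough that $\varepsilon^2g(h)$ is $C^2$-small on $W'$. From now on $M=f^{-1}(\varepsilon)$, and $W\subset W'\subset M$.

### 3.3. A fibration over the cylinder

Choose a Morse function $k$ on $M$, with distinct critical values, such that $W=\{k\le-1\}$ and $W'=\{k\le0\}$. We require $k$ to be an increasing affine function of $h$ on $W'\setminus W$. Reparametrizing $k$ separately on each $W_i$, we also arrange:

**(O)** If some $a_i$ equals $1$, fix one such index $e$. The lowest critical point of $k$ is a point $x_e\in W_e$. Next come all critical points in $W_0$, and then all others.

Let $\kappa\ge k$ be a smooth nondecreasing function of $k$ that equals $k$ on $W$ and is constant on $\{k\ge-\frac12\}$.

Let $Z=\mathbb R\times\mathbb R/\mathbb Z$, with holomorphic coordinate $\rho+i\theta$. Choose a smooth map $p:Z\to\bar\Delta_\varepsilon$ with nonnegative Jacobian such that:

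- $p^{-1}(0)$ is one point, near which $p$ is biholomorphic;
- $p=\varepsilon$ for $\rho\le-\frac12$;
- $p=\varepsilon e^{2\pi i\theta}$ for $\rho\ge\frac12$.

To construct it, map a small disc onto $\bar\Delta_\varepsilon$ and its complement into the boundary circle.

Let $f:E=p^*X\to Z$ be the pullback. It contains $W'\times Z$, so $\kappa$ defines a function on $E$, constant outside this product. Let $\kappa_\rho$ be nondecreasing in $\rho$, equal to $k$ for $\rho\le-1$ and to $\kappa$ for $\rho\ge-\frac12$. For small $\delta>0$ put
$$\Omega=p^*\Omega_X+\delta\,d(\kappa_\rho\,d\theta).$$
This form has the following properties.

**(E1)** It has nonnegative curvature, is flat for $|\rho|\ge1$, and is Kähler near $\Sigma$. For $\rho\geq-\frac12$ the added term does not change the curvature, because $\kappa$ and $g(h)$ Poisson commute on $W'$.

**(E2)** On $W\times Z$ it equals $\omega_M+\delta\,d(k\,d\theta)$. Each critical point $x\in W$ of $k$ gives a horizontal section $x\times Z$ of zero area.

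**(E3)** The monodromy of the negative end is the flow of $\delta k$. Its fixed points are the critical points of $k$, and they are nondegenerate.

**(E4)** The monodromy of the positive end is Hamiltonian, since $\varphi=1$. Its fixed points are the critical points of $k|_W$, and they are nondegenerate. Indeed, on $W'$ it is the flow of the $C^2$-small function $\varepsilon^2g(h)+\delta\kappa$, which has no critical points outside $W$. Outside $W'$, Lemma 3.3 applies.

**(E5)** The periods of $\Omega$ are integers, and $c_1(TE)=-\sum a_i[D_i]$. The first claim holds because $[\Omega]$ is pulled back from $X$. For the second, Mayer–Vietoris and $b_1(M)=0$ show that $H_2(E)$ is spanned by cycles in the singular fibre.

Choose an almost complex structure $J$ on $E$ that makes $f$ holomorphic, preserves the horizontal planes, and is compatible with $\Omega$ on the fibres. Take it to be the given complex structure near $\Sigma$. On the ends, take it to be $\rho$-invariant and generic. On the negative end, take it close to a $\theta$-independent structure for which $k$ is Morse–Smale, fixed before $\delta$ is chosen.

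## 4. Counting sections

### 4.1. The two Floer complexes

Call the fixed points in (E3) and (E4) *generators*. Give a negative generator its Morse index as degree. Give a positive generator $y\in W_i$ the degree
$$|y|=\operatorname{ind}_k(y)+2a_i.$$

Let $u$ be a cylinder in $E$ from a generator $x$ to a generator $y$. We can close it up to a torus using the sections in (E2) and a cylinder $(\text{path})\times S^1$ in the negative end. Those sections have area and index zero. The last cylinder has area $\delta(k(y)-k(x))$ and index $\operatorname{ind}_k(y)-\operatorname{ind}_k(x)$. So (E5) has two consequences.

First, the *weight*
$$w(u)=\int u^*\Omega-\delta\,(k(y)-k(x))$$
is an integer.

Second, a cylinder within one end has index $|y|-|x|$. A section from the negative to the positive end has index
$$|y|-|x|-2\sum a_jm_j,\qquad m_j=u\cdot D_j.\tag{3}$$

By (E1), a holomorphic section, possibly broken and with bubbles, has nonnegative $\Omega$-area. The area is zero only for a horizontal section. The same holds for Floer trajectories in either end. We take $\delta(\max k-\min k)<1$. All these curves then satisfy
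$$w\ge0,\qquad\text{and}\qquad w=0\ \Longrightarrow\ k(y)>k(x)\ \text{ or }\ u\text{ is horizontal with }y=x.\tag{4}$$

Since $c_1(M)=0$, the Floer complexes of the two ends are defined by classical transversality [HS]. Count trajectories with weight $T^{w}$. This gives finite free graded complexes $\mathcal C_-$ and $\mathcal C_+$ over $\mathbb Q[[T]]$. Put $\mathbb K=\mathbb Q((T))$. We use two standard facts.

**(F1)** For small $\delta$, the complex $\mathcal C_-/T$ is the Morse cochain complex of $k$ [HS, §7]. Moreover $H^*(\mathcal C_-\otimes\mathbb K)\cong H^*(M;\mathbb K)$. Comparing ranks shows that every class in $H^*(\mathcal C_-/T)$ lifts to a cocycle of $\mathcal C_-$.

**(F2)** There is an integer $d$ with $H^j(\mathcal C_+\otimes\mathbb K)\cong H^{j-d}(M;\mathbb K)$ for all $j$. This is Hamiltonian invariance. On the contractible orbits our grading agrees with the usual one up to a shift, and the other free homotopy classes contribute no cohomology.

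### 4.2. Chain maps

Let $\mathbf e_0,\dots,\mathbf e_r$ be the standard basis of $\mathbb Z^{r+1}$.

**Lemma 4.1.** *For every $N\ge1$ there are chain maps*
$$S_m:\mathcal C_-/T^N\to\mathcal C_+/T^N\qquad(m\in\mathbb Z^{r+1})$$
*of degree $2\sum a_jm_j$, with the following property modulo $T$. If $x\in W_i$, the coefficient of $x$ in $S_{\mathbf e_i}x$ is $\pm1$. Every other nonzero coefficient of $y$ in $S_mx$ has $k(y)>k(x)$.*

The map $S_m$ counts sections with intersection numbers $m_j$. Spheres in the singular fibre can have negative Chern number, so we obtain the counts from the following theorem.

**Floer differential** [FO, Pa]. *Let $P$ be a closed symplectic manifold with a compatible almost complex structure and a nondegenerate Hamiltonian. There are rational numbers $n(x,y,\beta)$, indexed by contractible 1-periodic orbits $x,y$ and relative homology classes $\beta$ of index one cylinders joining them, such that:*

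- **(V1)** *$n(x,y,\beta)=0$ if the compactified moduli space of trajectories is empty.*
- **(V2)** *$n(x,y,\beta)$ is the usual signed count if that space consists of regular unbroken cylinders without bubbles.*
- **(V3)** *$\sum_{z}\sum_{\beta_1+\beta_2=\beta}n(x,z,\beta_1)\,n(z,y,\beta_2)=0$.*

*Proof of Lemma 4.1.* We realize sections of $E$ as Floer trajectories in a closed manifold.

**The manifold.** Both ends have Hamiltonian monodromy. So each is a product with form $\omega_M+d(G_\pm d\theta)$. Cut off $G_\pm$ over $|\rho|>4$, slowly enough that $|\partial_\rho G_\pm|<1$. Then close up the base to a sphere with area form $\sigma=d\rho\wedge d\theta$. This gives a closed symplectic manifold $(P,\Omega+f^*\sigma)$ containing $E|_{|\rho|\le4}$. Extend $J$ compatibly.

**The Hamiltonian.** Choose a function $\ell_0$ on $[-4,4]$ with $\ell_0=\rho$ on $[-1,1]$ and $|\ell_0''|\le2$. Require $\ell_0'$ to be positive on $(-2,2)$, to have simple zeros at $\pm2$, and to lie in $(-1,0)$ for $|\rho|>2$. Put
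$$\ell(\rho,\psi)=\ell_0(\rho)+b(\rho)(1-\cos2\pi\psi).$$
Here $b$ is a small positive multiple of a cutoff function supported in $1<|\rho|<3$ and equal to $1$ near $\pm2$. Then $\|\operatorname{Hess}\ell\|<2\pi$. The critical points of $\ell$ are $(\pm2,0)$ and $(\pm2,\frac12)$, and they are nondegenerate.

With time variable $\tau\in\mathbb R/\mathbb Z$, set
$$H_\tau=\ell(\rho,\theta-\tau)-\rho$$
over $|\rho|\le4$, and extend it arbitrarily to $P$. It vanishes over $|\rho|\le1$. Over $1\le|\rho|\le4$ the fibration is flat, so the Hamiltonian vector field is the horizontal lift of the one on the base.

The 1-periodic orbits over $\gamma_\pm(\tau)=(\pm2,\tau)$ are the generators of $\mathcal C_\pm$. They are nondegenerate. Those over $\gamma_-$ bound discs in the negative cap, and by (E2) those over $\gamma_+$ are contractible too.

**Confinement.** We use a barrier argument as in [MR]. Let $\chi(\rho)\ge0$ be positive exactly for $3<|\rho|<4$. Call a class of cylinders between generators *admissible* if $f^*(\chi\sigma)$ integrates to zero on it.

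Let $u(s,\tau)$ be a Floer cylinder and $v=f\circ u$. Then
$$\chi\,|\partial_sv|^2\,ds\wedge d\tau=v^*(\chi\sigma)+\partial_s(B\circ v)\,ds\wedge d\tau,\qquad dB=\chi\,dH.$$
Sum this identity over a broken trajectory in an admissible class, including the nonnegative $\chi\sigma$-areas of its bubbles. The terms involving $B$ cancel, since $B$ is constant on $|\rho|\le3$. So the total is zero. It follows that $\partial_sv=0$ wherever $\chi>0$, and that no cylinder or bubble can enter that region.

The whole trajectory therefore lies over $|\rho|\le3$. Its bubbles lie in fibres, and all its loops wind once around the annulus.

**Projection to the base.** Write $v=\bar v+(0,\tau)$. The loops of $\bar v$ are contractible, and
$$\partial_s\bar v+i\,\partial_\tau\bar v=\nabla\ell(\bar v).$$
We apply the Fourier estimate of [SZ]. The function $\xi=\partial_\tau\bar v$ has mean zero in $\tau$, so
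$$2\pi\|\xi\|_{L^2}\le\|(\partial_s+i\partial_\tau)\xi\|_{L^2}\le\sup\|\operatorname{Hess}\ell\|\cdot\|\xi\|_{L^2}.$$
Applied on a circle, this shows that base orbits of winding number one are critical points of $\ell$. In particular they are nondegenerate, so $\xi$ decays exponentially on each cylinder. Applied on the cylinder, the estimate gives $\xi=0$. Thus $\bar v$ is an upward gradient line of $\ell$.

The gradient flow never decreases the distance to $\psi=0$. So a broken gradient line between points of $\{(\pm2,0)\}$ is either constant or the unique unbroken line from $(-2,0)$ to $(2,0)$.

These base solutions are regular. The estimate above gives invertibility on the nonzero Fourier modes. On the zero mode the linearized operator is
$$\operatorname{diag}(\partial_s-\ell_0'',\ \partial_s-4\pi^2b).$$
It is invertible at the constant solutions. Along the nonconstant line it is surjective with one-dimensional kernel.

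Trajectories over the constant solutions are exactly the Floer trajectories defining $\mathcal C_\pm$. The nonconstant solution $v$ is a diffeomorphism onto $\{|\rho|<2\}$, and is a translation over $|\rho|\le1$. Since $J$ is $\rho$-invariant on the ends, trajectories over it, modulo translation, are exactly the holomorphic sections of $E$. In both cases the linearized operator is triangular. So regularity in the fibre direction implies regularity in $P$.

**Nondegeneracy.** All these trajectories have graphs in the compact set
$$\mathcal G=\{(\tau,z): f(z)=(\rho,\tau)\text{ for some }|\rho|\le2\}.$$
Every 1-periodic orbit other than a generator leaves a fixed neighbourhood of $\mathcal G$. No orbit meets $3\le|\rho|\le4$. So there are nondegenerate Hamiltonians $H^\nu\to H$ that equal $H$ near $\mathcal G$ and over the barrier.

Confinement holds for $H^\nu$ as well. In the confined region, all orbits of $H$ with winding number one are nondegenerate, so Gromov–Floer compactness applies. For large $\nu$, every broken admissible $H^\nu$-trajectory of weight less than $N$ between generators lies close to $\mathcal G$. It is therefore an $H$-trajectory. Fix such a $\nu$.

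**The maps.** Define
$$S_mx=\sum n(x,y,\beta)\,T^{w(\beta)}y,$$
summing over positive generators $y$ and admissible classes with $\beta\cdot D_j=m_j$ and $w(\beta)<N$. Its degree is given by (3).

By (V2), the counts over $\gamma_\pm$ are the differentials of $\mathcal C_\pm$. These trajectories do not meet the divisors $D_j$. So (V1) and (V3) show that each $S_m$ is a chain map modulo $T^N$, after absorbing degree-dependent signs into the generators.

By (4), the only contribution of weight zero with $k(y)\le k(x)$ is the section $x\times Z$. If $x\in W_i$, it has $m=\mathbf e_i$ and index zero. By (E2), an element $\xi$ of the kernel of its vertical linearization satisfies
$$\partial_\rho\xi+J(\partial_\theta\xi-R\xi)=0,$$
with $R$ constant and infinitesimally symplectic. Hence
$$\int|\partial_\rho\xi|^2=\int\omega_M(\partial_\rho\xi,\partial_\theta\xi-R\xi)=0$$
by Stokes' theorem, and $\xi=0$. The section is regular and contributes $\pm1$. ∎

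## 5. Proof of Proposition 2.1

Over $\mathbb Q[[T]]$, the complex $\mathcal C_+$ is a direct sum of rank one complexes and two-term complexes with differential $T^l$. Let $t_j$ be the number of two-term summands in degrees $j,j+1$ with $l>0$. Choose $N$ larger than every exponent $l$. By (F2),
$$r_j:=\dim H^j(\mathcal C_+/T)=b_{j-d}(M)+t_{j-1}+t_j.\tag{5}$$
Call a class in $H^j(\mathcal C_+/T)$ *liftable* if it comes from $H^j(\mathcal C_+/T^N)$. The liftable classes form a subspace of dimension
$$b_{j-d}(M)+t_{j-1}.\tag{6}$$

Let $\bar S_m$ be the reduction of $S_m$ modulo $T$. It kills all critical points outside $W$, since these are higher than every positive generator. So it factors through the quotient Morse complex $C^*(W)=\bigoplus C^*(W_i)$. Define
$$\Theta:\bigoplus_iC^{*-2a_i}(W_i)\to\mathcal C_+/T,\qquad\Theta|_{C^*(W_i)}=\bar S_{\mathbf e_i}.$$
This is a graded chain map. By Lemma 4.1 it is triangular with diagonal entries $\pm1$, so it is an isomorphism. Therefore
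$$r_j=\sum_ib_{j-2a_i}(D_i^\circ).\tag{7}$$

In particular $r_j=0$ for $j<0$, while $r_0=1$ and $r_1=b_1(U)=0$. By (5), $t_{-1}=t_0=t_1=0$ and $d=0$. By (6), the liftable classes of degree two form a space of dimension exactly $b_2(M)$.

Suppose some $a_i$ equals $1$, and let $e$ be the index fixed in (O). By (F1), the degree two classes
$$\bar S_{\mathbf e_0}(\alpha)\quad(\alpha\in H^2(M)),\qquad\bar S_{\mathbf e_e}(1)$$
are liftable. Apply $\Theta^{-1}$ and project to $H^2(W_0)\oplus H^0(W_e)=H^2(U)\oplus\mathbb Q$. The second coordinate is the coefficient of $x_e$.

Write a Morse cocycle for $\alpha$ as $\alpha_0+\alpha'$, where $\alpha_0$ is its part in $W_0$. The point $x_e$ has Morse index zero, so it does not occur in $\alpha'$. By (O), $\alpha'$ involves only points higher than $x_e$ and than every critical point in $W_0$. By triangularity, the same is true of $\Theta^{-1}\bar S_{\mathbf e_0}\alpha'$. So $\bar S_{\mathbf e_0}(\alpha)$ projects to $(\alpha|_U,0)$.

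The cocycle $1$ is the sum of the local minima. Since $x_e$ is the lowest critical point, only the input $x_e$ contributes to the output $x_e$. So $\bar S_{\mathbf e_e}(1)$ projects to a vector with second coordinate $1$.

The map $H^2(M)\to H^2(U)$ is injective. We have thus found $b_2(M)+1$ independent liftable classes, a contradiction.

Hence $a_i\ge2$ for all $i\ge1$. By (7), $r_2=b_2(U)$ and $r_3=b_3(U)$. By (5),
$$r_3-r_2=b_3(M)-b_2(M)+t_3,$$
which gives (1). ∎

## 6. Proof of Proposition 2.2

Suppose $L$ is not ample on $Y_0$. Fix a relatively ample bundle $A$.

### 6.1. An extremal class

On $Y_0$, the bundle $L$ is nef and big and the canonical class is trivial. Write $L$ as an ample $\mathbb Q$-divisor plus an effective one, and apply the cone theorem to a small multiple of the latter. We obtain an extremal ray on which $L$ vanishes. It is generated by a rational curve and has a birational contraction $c:Y_0\to\bar Y$.

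We claim that all fibres of $c$ have dimension at most one. Otherwise a prime divisor $D$ is contracted to a point $p$, and $-D$ is $c$-ample. Relative Kawamata–Viehweg vanishing gives $Rc_*\mathcal O(-D)=\mathfrak m_p$ and $Rc_*\mathcal O=\mathcal O$. Therefore
$$H^1(\mathcal O(D))^\vee=H^2(\mathcal O(-D))=H^2(\mathfrak m_p)=H^2(\mathcal O_{Y_0})=0.$$
The bundle $\mathcal O(D)$ extends to nearby fibres because $H^2(\mathcal O)=0$, and by this vanishing so does its section. We obtain a nonzero effective divisor $D_t$ with $L^2\cdot D_t=0$. This contradicts ampleness on $Y_t$ and proves the claim.

Let $\beta$ be the class of a rational curve of least $A$-degree on the ray.

### 6.2. A closed fibration

Using the trivialization in Lemma 2.3, glue $M\times(\text{disc})$ to $Y|_{\bar\Delta}$. We obtain a smooth fibre bundle $P\to S^2$. Choose an almost complex structure for which the projection is holomorphic. Take it to be the given structure on $Y|_{\bar\Delta}$, and to be tamed by $\omega_M$ on the added fibres.

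For small $\delta>0$, the fibres carry taming symplectic forms in class $L+\delta A$. These are Kähler forms over $\bar\Delta$ and the forms $\omega_M+\delta\alpha_z$ over the added disc. Since $b_1(M)=0$, the bundle $P$ is a Hamiltonian fibration. In particular, it has a taming symplectic form. Also $H^2(P)\to H^2(M)$ is onto, so we may extend $L$ and $A$ to $P$.

Every nonconstant holomorphic sphere in a fibre has nonnegative $L$-degree. The degree is positive unless the sphere lies in $Y_0$. By extremality and minimality, $\beta$ is indecomposable in the monoid generated by the classes of these spheres, taken modulo torsion.

Consequently, each unmarked genus zero stable map of class $\beta$ is the normalization of a curve contracted by $c$. By §6.1, their moduli space has dimension at most one. Deformation theory in the smooth fourfold $Y$ gives dimension at least one, which is the expected dimension. The almost complex structure is integrable near these curves. So the virtual class is the fundamental cycle, with positive multiplicities. The curves sweep out a surface, and hence
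$$\mathrm{GW}_\beta(A^2)>0.\tag{8}$$

### 6.3. A divisibility relation

Let $F\in H^2(P)$ be the fibre class. We work over the Novikov ring of $H_2(P;\mathbb Z)/\text{torsion}$, which is a domain. All cohomology classes below have even degree.

Let $\circ$ be the part of the quantum product coming from classes of $F$-degree zero. It is associative, preserves degrees, and satisfies $F\circ a=Fa$. Put
$$\langle a_1,\dots,a_j\rangle=\sum_{F\cdot\sigma=1}\mathrm{GW}_\sigma(a_1,\dots,a_j)\,q^\sigma,\qquad S=\langle\mathrm{pt}\rangle.$$

The Seidel element of $P$ is an invertible homogeneous element of $QH^*(M)$ [Se1, LMP]. Since $c_1(M)=0$, this ring is concentrated in degrees $0$ to $6$. So the Seidel element is a nonzero multiple of the unit, which means that $S\ne0$.

Apply the WDVV equation to $a,b,F,Fc$ and take the part of $F$-degree one. Using $F^2=0$ and the divisor axiom, we get
$$\langle a\circ b,Fc\rangle-\langle a,F(b\circ c)\rangle=\langle Fa,b,Fc\rangle.\tag{9}$$
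For $a=F$ and $\deg b+\deg c=6$, this gives
$$\langle Fb,Fc\rangle=S\int_PFbc.\tag{10}$$

Now let $b\in H^2(P)$, and define $\partial_bq^\sigma=(b\cdot\sigma)q^\sigma$. If $\deg a+\deg c=6$, then (10) and the divisor axiom show that the right side of (9) is $(\partial_bS)\int_PFac$. Take $a=b^{\circ i}$ and $c=b^{\circ(3-i)}$, and sum over $i=0,\dots,3$. The left sides telescope, giving
$$S\,I_4(b)=4\,(\partial_bS)\,I_3(b),\qquad I_4(b)=\int_Pb^{\circ4},\quad I_3(b)=\int_PF\,b^{\circ3}.\tag{11}$$

Put $b=xL+yA$. Let $R$ be the subring of series supported on the monoid of §6.2. Both $I_3$ and $I_4$ lie in $R[x,y]$. The coefficient of $x^3$ in $I_3$ has constant term $L^3>0$, so it is a unit of $R$. We can therefore divide $I_4$ by $I_3$ with remainder in $R[x,y]$. By (11) the remainder is zero. Thus
$$I_4=I_3\,\lambda$$
for a linear form $\lambda\in R[x,y]$.

Compare the coefficients of $q^\beta$. That of $I_3$ is $\mathrm{GW}_\beta(b,b,Fb)$, which vanishes because all curves of class $\beta$ lie in one fibre. That of $I_4$ is $2\,\mathrm{GW}_\beta(b,b,b^2)$. Since $\beta$ is indecomposable and $L\cdot\beta=0$, we obtain
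$$2y^2(A\cdot\beta)^2\,\mathrm{GW}_\beta(b^2)=\lambda_\beta(x,y)\int_M(xL+yA)^3.$$
The cubic on the right is not divisible by $y$. So $y^2$ divides the linear form $\lambda_\beta$, which forces $\lambda_\beta=0$. This contradicts (8). ∎

This completes the proofs of Theorems A and B.

## 7. Proof of Corollary C

Let $\mathcal M$ be the moduli stack of polarized Calabi–Yau threefolds with the given Hilbert polynomial. Here a polarization is a section of the relative Picard scheme. This is a separated Deligne–Mumford stack with quasi-projective coarse space $\mathsf M$ [Vi]. Choose a projective closure $\bar{\mathsf M}$, and let $\Gamma\subset B\times\bar{\mathsf M}$ be the closure of the graph of $B^\circ\to\mathsf M$.

Every point of $\Gamma$ is a limit along an algebraic curve meeting the graph. The intersection of $B^\circ$ with a small ball in $B$ is simply connected. So the family over the normalization of this curve has trivial symplectic monodromy at the limit point. By Theorem A, the limit lies in $\mathsf M$. Hence $\Gamma\subset B\times\mathsf M$.

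The period map extends from $B^\circ$ to $B$ [Gr, §9]. By continuity, the period map of $\mathsf M$ is constant on each fibre of $\Gamma\to B$. By local Torelli, that period map has discrete fibres. So $\Gamma\to B$ is finite and birational, hence an isomorphism. We obtain a morphism $B\to\mathsf M$.

Étale locally on $\mathsf M$, we have $\mathcal M=[V/G]$ with $V$ affine and $G$ finite. The family over $B^\circ$ gives a $G$-torsor with an equivariant map to $V$. The torsor extends by Zariski–Nagata purity, and the map extends by normality. These extensions are unique, so they glue to a morphism $B\to\mathcal M$.

The total space of the resulting family is smooth, so $L$ extends to it. The extension represents the polarization and is therefore relatively ample. ∎

## 8. Proof of Theorem D

We use varieties whose projective dual has codimension greater than one. Their symplectic topology was studied by Biran–Jerby [BJ].

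The Grassmannian $\mathrm{Gr}(2,5)\subset\mathbb P^9$ and the spinor tenfold in $\mathbb P^{15}$ are arithmetically Gorenstein and isomorphic to their duals (see [Ei]). Write $K_V=\mathcal O(-\iota)$ and use the following data.

| $n$ | $V$ | $\iota$ | $\operatorname{codim}V^\vee$ | $(d_1,\dots,d_c)$ |
|---|---|---|---|---|
| 4 | $\mathrm{Gr}(2,5)$ | 5 | 3 | $(2,2,2)$ |
| 5 | $\mathrm{Gr}(2,5)$ | 5 | 3 | $(3,3)$ |
| 6 | spinor tenfold | 8 | 5 | $(1,2,2,2,2)$ |

In each case $2\le c\le\operatorname{codim}V^\vee$, $\sum d_j=\iota+1$, and $n=\dim V+1-c$.

Let $\hat V$ be the projective cone over $V$, with vertex $o=[1:0:\dots:0]$. Choose general forms $q_j$ of degree $d_j$ vanishing at $o$. For $t\in\mathbb C^c$, put
$$X_t=\hat V\cap\{q_j=t_jx_0^{d_j}\text{ for }j=1,\dots,c\},$$
polarized by $\mathcal O(1)$.

**The nearby fibres are smooth.** Let $l=(l_1,\dots,l_c)$ be the linear part of $q=(q_1,\dots,q_c)$ at $o$. The $l_j$ span a general $\mathbb P^{c-1}$ of hyperplanes, which misses $V^\vee$. So $l$ is surjective on every tangent space of the punctured affine cone. These tangent spaces form a compact family. Hence $q$ is a submersion on a punctured neighbourhood of $o$ in $\hat V$.

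By Bertini's theorem, $X_0$ is smooth away from $o$. Only $X_0$ contains $o$. So $X_t$ is smooth for all $t\ne0$ in a Zariski neighbourhood $B$ of $0$. These fibres are arithmetically Cohen–Macaulay with trivial canonical bundle, so they are Calabi–Yau manifolds.

**The monodromy is trivial.** Restrict the family to a line through $0$. Since $c\ge2$, a small circle in this line is contractible in a punctured ball of $\mathbb C^c$. Thus $\varphi=1$.

**There is no good reduction.** Blowing up $o$ resolves $X_0$. The exceptional divisor is the smooth linear section $V\cap\{l=0\}$. It has degree greater than one, so $o$ is a singular point. Its canonical bundle is $\mathcal O(c-\iota)$ and its normal bundle is $\mathcal O(-1)$. The discrepancy is therefore $\iota-c-1>0$, and $X_0$ is terminal.

Let $X$ be any finite base change of the family over the line, and suppose that it has a smooth polarized model $Y$. The pairs $(X,X_0)$ and $(Y,Y_0)$ are plt with trivial log canonical class. Their generating logarithmic volume forms differ by a unit times a power $s^m$ of the base parameter. The log discrepancies of $Y_0$ over $(X,X_0)$ and of $X_0$ over $(Y,Y_0)$ are $m$ and $-m$, in some order. Both are nonnegative, so $m=0$.

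As the pairs are plt, $X_0$ and $Y_0$ define the same valuation. So $X\dashrightarrow Y$ is an isomorphism in codimension one. It identifies relatively ample bundles, so it is an isomorphism. This is impossible because $X_0$ is singular. In particular, the smooth polarized family over $B\setminus\{0\}$ does not extend to a smooth polarized family over $B$.

For $n\ge7$, take the product of the four-dimensional example with a fixed Calabi–Yau manifold of dimension $n-4$. The same arguments apply. ∎
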